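\documentclass[a4paper,12pt]{article}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\h}{\mathsf{h}}
\newcommand{\B}{\mathcal{B}}
\newcommand{\T}{\mathcal{T}}
\newcommand{\N}{\mathcal{N}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\I}{\mathfrak{I}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\diag}{\operatorname{diag}}
\newcommand{\md}{\mathrm{d}}
\newcommand{\me}{\mathrm{e}}
\newcommand{\mi}{\mathrm{i}}
\newcommand{\bt}{\bar\theta}
\newcommand{\eps}{\varepsilon}

\begin{document}
\title{Optimal Hypercontractivity and Entropy Decay of a Gaussian Quantum Markov Semigroup}
\author{Claude}
\date{Autonomous unpublished manuscript}
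\maketitle

\begin{abstract}
Fagnola, Poletti, Sasso and Umanit\`a found the optimal $L^2$ convergence rate of a Gaussian quantum Markov semigroup with a faithful invariant state. We solve the corresponding problems for $L^p$ norms and for relative entropy. For all $1<p\le q<\infty$ and all times, the semigroup is a contraction from $L^p$ to $L^q$ if an explicit matrix inequality holds, and is unbounded otherwise. From this we obtain the exact contraction coefficient of relative entropy at every time, and the optimal modified logarithmic Sobolev constant as the lowest eigenvalue of an explicit matrix. This constant is at least twice the GNS spectral gap, and it is strictly positive exactly when the KMS spectral gap is. The hypercontractivity criterion and the entropy coefficient hold for every Gaussian channel on finitely many modes with faithful Gaussian reference states. Neither detailed balance nor gauge covariance is needed.
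\end{abstract}

\section{Introduction}

A classical Ornstein--Uhlenbeck semigroup $(T_t)_{t\ge0}$, with drift matrix $Z$ and invariant Gaussian law of covariance $S$, is governed by the number
\[
\eta_t=\|S^{1/2}\me^{tZ}S^{-1/2}\|^2 .
\]
Both variance and relative entropy are contracted by this factor. Moreover, by Nelson's theorem, $T_t$ maps $L^p$ into $L^q$ if and only if $(q-1)\eta_t\le p-1$, and it is then a contraction (see \cite{Nelson,CMG,AE}).

A Gaussian quantum Markov semigroup (QMS) $(\T_t)_{t\ge0}$ on $d$ bosonic modes sends each Weyl operator $W(z)$ to a multiple of $W(\me^{tZ}z)$, where $Z$ is a real $2d\times2d$ matrix. Suppose it has a faithful invariant Gaussian state $\rho$ with covariance $S$. Fagnola, Poletti, Sasso and Umanit\`a \cite{FPSU} proved that its spectral gap is one half of the lowest eigenvalue of
\begin{equation}\label{eq:gapmatrix}
-\Sigma^{-1}(Z^T\Sigma+\Sigma Z).
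\end{equation}
Here $\Sigma=S+\mi J$ for the GNS embedding, and $\Sigma$ is the matrix $\breve S$ of \eqref{eq:matrices} below for the KMS embedding. We denote the two numbers by $g$ and $\breve g$. The present paper gives exact quantum counterparts of the other two classical statements.

\begin{definition}
For $1<p<\infty$ let $\|x\|_{p,\rho}=\|\rho^{1/2p}x\rho^{1/2p}\|_p$, where $\|\cdot\|_p$ is the Schatten norm. Let $D(\omega\|\rho)=\tr\omega(\log\omega-\log\rho)$. The \emph{entropy rate} of $\T$ is the largest $\hat g\ge0$ such that
\[
D(\T_{*t}\omega\|\rho)\le\me^{-2\hat gt}D(\omega\|\rho)\qquad\text{for all states $\omega$ and all }t\ge0 .
\]
\end{definition}

The norm $\|\cdot\|_{2,\rho}$ is that of the KMS embedding, and $2\hat g$ is the optimal modified logarithmic Sobolev constant. Write $S(\theta)$ for the covariance of the Gaussian state $\rho^\theta/\tr\rho^\theta$. Our main result (Theorem \ref{thm:main}) says that, for $1<p\le q<\infty$, the inequality $\|\T_t(x)\|_{q,\rho}\le\|x\|_{p,\rho}$ holds for all $x$ if and only if
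\begin{equation}\label{eq:introcrit}
\me^{tZ^T}\big(S(1/q)-S\big)\me^{tZ}\le S(1/p)-S ,
\end{equation}
and that otherwise it fails with every constant. In the classical case $S(1/p)=pS$, and \eqref{eq:introcrit} is Nelson's condition. Letting $p,q\to\infty$ we find the exact entropy contraction coefficient (Theorem \ref{thm:entropy}). It follows that $2\hat g$ is the lowest eigenvalue of \eqref{eq:gapmatrix} for a third matrix, $\Sigma=\lim_{\theta\to0}\theta S(\theta)$. We also show that $\hat g\ge g$, and that $\hat g>0$ if and only if $\breve g>0$.

Much has been added to the $L^2$ theory since \cite{FPSU}. Wirth \cite{Wirth} proved the inequality $\breve g\ge g$ conjectured there. Li characterized the positivity of $\breve g$ \cite{Li1} and computed the gaps of the intermediate embeddings \cite{Li2}. Beyond $L^2$, the closest work is that of Liu, Wan and Wu \cite{LWW}. They showed that the \emph{complete} modified logarithmic Sobolev constant, which allows an auxiliary system, equals $2g$; this implies $\hat g\ge g$. For stable $Z$ they proved hypercontractivity at sufficiently large times, with explicit exponent curves when $\breve g>0$. The constant $2\hat g$ can be positive when the complete constant vanishes (Section \ref{sec:one}).

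The other sharp results known to us concern special models or endpoint exponents. For the reversible quantum Ornstein--Uhlenbeck semigroup, whose hypercontractivity goes back to \cite{CS}, the entropy rate was found in \cite{CM,DH}. Its one-mode logarithmic Sobolev constants were found in \cite{BR}, and Beigi and Mehrabi \cite{BM} proved that the constant for $p=2$ tensorizes. Unweighted $p\to q$ norms of one-mode quantum-limited channels are computed in \cite{DTG}, and minimum output R\'enyi entropies of general Gaussian channels in \cite{GA}. The beam splitter is the subject of the entropy photon-number inequality \cite{OAI} and of the Young inequality in \cite{Young}. We know of no earlier determination of $\hat g$, or of the hypercontractive region, for a general Gaussian QMS.

Our proof uses two existing ideas. As in Lieb's work on Gaussian kernels \cite{Lieb}, we make the map compact and show that a maximizer must be Gaussian. As in OpenAI's proof of the entropy photon-number inequality \cite{OAI}, we do so by combining the second variation at the extremizer with an interpolation theorem for quadratic forms. Section 3 of \cite{OAI} proves such a theorem for the logarithmic mean, by means of a quadratic minimum with one auxiliary weight and a Stieltjes representation for the derivative of an implicit function. Our Section \ref{sec:tensor} is modelled on that argument. What is new there is the treatment of the weights that arise from Schatten norms, which depend on the exponent and therefore differ on the two sides of the inequality. No result of \cite{OAI} is used without proof.

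Section \ref{sec:prelim} fixes the notation, and Section \ref{sec:tensor} proves a tensorization property of finite matrices. The hypercontractivity theorem is proved in Section \ref{sec:hyper} and applied to entropy in Section \ref{sec:entropy}. Section \ref{sec:one} treats one mode. The proofs of three scalar lemmas are postponed to Appendices \ref{app:A}, \ref{app:B} and \ref{app:C}.

\section{Gaussian semigroups and Gaussian maps}\label{sec:prelim}

On the Fock space $\h=\Gamma(\C^d)$ let $a_j,a_j^\dagger$ be the annihilation and creation operators and $W(z)=\exp\sum_j(z_ja_j^\dagger-\bar z_ja_j)$. We regard $z$ as a vector of $\R^{2d}$ and define $J$ by $z^TJz'=\Im\langle z,z'\rangle$. The Schatten classes are denoted by $\I_p$ and the exponent conjugate to $p$ by $p'$. For $0<\theta<1$ we write $\bt=1-\theta$ and use the even positive functions
\[
h_\theta(u)=\frac{\sinh\theta u}{\sinh u},\qquad f_\theta(u)=\frac{\sinh\bt u}{\sinh\theta u}=\frac1{f_{\bt}(u)} .
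\]

A state $\rho$ is Gaussian with covariance $S$ if $\tr\rho W(z)=\exp(\mi l^Tz-\frac12z^TSz)$. It is centred if $l=0$, and faithful if and only if $S+\mi J>0$. In the faithful case $S=M^T\diag(\coth v_j)M$, with $M$ symplectic and $v_j>0$; each diagonal entry is repeated for the two real coordinates of its mode. A Gaussian unitary then brings $\rho$ to the \emph{normal form} $\prod_j(1-\me^{-2v_j})\exp(-2v_ja_j^\dagger a_j)$ (see \cite[Appendix C]{FPSU}). We set
\begin{equation}\label{eq:matrices}
\begin{gathered}
S(\theta)=M^T\diag(\coth\theta v_j)M,\qquad \breve S=M^T\diag(1/\sinh v_j)M,\\
\hat S=M^T\diag(1/v_j)M=\lim_{\theta\to0}\theta S(\theta).
\end{gathered}
\end{equation}

Let $\h_0,\h_1$ be Fock spaces with finitely many modes. A \emph{Gaussian map} is a normal unital completely positive map $\Phi:\B(\h_1)\to\B(\h_0)$ such that
\[
\Phi(W(z))=\exp\big(\mi l^Tz-\tfrac12z^TYz\big)W(Xz),
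\]
with $X$ real and $Y$ real symmetric. Such a map exists if and only if $Y+\mi(J-X^TJX)\ge0$ \cite{DVV}. The maps of a Gaussian QMS are Gaussian, with $X=\me^{tZ}$.

From now on $\rho_0$ and $\rho_1=\Phi_*\rho_0$ are faithful Gaussian states, so that $S_1=X^TS_0X+Y$. All our statements are invariant under Gaussian unitaries, and in the proofs we take both states in normal form. With $\widetilde W_i(z)=\me^{z^TS_iz/2}W(z)$ we then have
\begin{equation}\label{eq:cp}
\Phi(\widetilde W_1(z))=\widetilde W_0(Xz),\qquad X^T(S_0\pm\mi J)X\le S_1\pm\mi J .
\end{equation}

For a state in normal form put $b_j=\sqrt{2\sinh v_j}\,a_j$, $b_{-j}=b_j^*$ and $w_{\pm j}=\pm v_j$. Then, for $k=\pm1,\dots,\pm d$,
\begin{equation}\label{eq:comm}
b_k\rho^t=\me^{-2tw_k}\rho^tb_k,\qquad[b_k,b_k^*]=2\sinh w_k,\qquad\tr\rho\,b_k^*b_k=\me^{-w_k}.
\end{equation}
The formula $W(z)=\exp(\mi\sum_kz^kb_k)$ defines coordinates $z^k$, which we extend complex linearly to $\C^{2d}$. Since $\coth\theta v-\coth v=f_\theta(v)/\sinh v$,
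\begin{equation}\label{eq:forms}
z^*(S\pm\mi J)z=\sum_k\me^{\mp w_k}|z^k|^2,\qquad z^*(S(\theta)-S)z=\sum_kf_\theta(w_k)|z^k|^2 .
\end{equation}
In the same way $\breve S$ and $\hat S$ correspond to the weights $1$ and $\sinh w_k/w_k$. We write $X_{jk}$ for the entries of $X$ in these coordinates.

Finiteness criteria of the following kind appear in \cite{SLW}.

\begin{lemma}\label{lem:trace}
Let $\tau,\sigma$ be centred Gaussian states with $\sigma$ faithful. Then $\tr(\tau\sigma^{-1})<\infty$ if and only if $S_\tau<S_\sigma$.
\end{lemma}
\begin{proof}
Put $\sigma$ in normal form and let $\psi_\zeta$ be the image of the vacuum under $W(\zeta)$. Expanding in the number basis and using $1-\me^{-2v}=2/(\coth v+1)$ gives, in the sense of quadratic forms,
\[
\sigma^{-1}=c\int\exp\big(2(J\zeta)^T(S_\sigma+1)^{-1}J\zeta\big)\,|\psi_\zeta\rangle\langle\psi_\zeta|\,\md\zeta .
\]
Also $\langle\psi_\zeta,\tau\psi_\zeta\rangle=c'\exp(-2(J\zeta)^T(S_\tau+1)^{-1}J\zeta)$. Hence the trace is finite exactly when $(S_\tau+1)^{-1}>(S_\sigma+1)^{-1}$.
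\end{proof}

\section{A tensorization property}\label{sec:tensor}

Fix $0<\theta_0\le\theta_1<1$ and abbreviate $f_i=f_{\theta_i}$.

\begin{definition}
Let $H_0,H_1$ be finite-dimensional Hilbert spaces with self-adjoint operators $u_0,u_1$. A linear map $T:H_1\to H_0$ is \emph{admissible} if
\[
T^*\me^{u_0}T\le\me^{u_1},\qquad T^*\me^{-u_0}T\le\me^{-u_1},\qquad T^*f_0(u_0)T\le f_1(u_1).
\]
\end{definition}

The aim of this section is to show that tensor products of admissible maps are admissible. We need three scalar facts. Recall that a \emph{Stieltjes function} has the form $s\mapsto c+\int_{[0,\infty)}(s+r)^{-1}\md\nu(r)$ with $c\ge0$ and $\nu\ge0$.

\begin{lemma}\label{lem:A}
For $0<\theta<1/2$ there is a function $B_\theta$ on $(0,\infty)$ such that $B_\theta(h_\theta(u)^2)=h_{\bt}(u)^2$ for all real $u$ and $B_\theta'$ is a non-zero Stieltjes function.
\end{lemma}

Let $B_\theta[s,s']=\int_0^1B_\theta'(ts+(1-t)s')\,\md t$ be the divided difference, and define
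\[
E_\theta(u,w)=\frac{f_\theta(u)f_\theta(w)}{B_\theta[h_\theta(u)^2,h_\theta(w)^2]} .
\]

\begin{lemma}\label{lem:B}
Let $\theta_0\le\theta_1<1/2$, $\phi=h_{\theta_1}h_{\bt_1}$ and $s=\phi/f_0$. For all real $u,w$,
\[
B_{\theta_1}[s(u),s(w)]\le B_{\theta_0}[h_{\theta_0}(u)^2,h_{\theta_0}(w)^2].
\]
\end{lemma}

\begin{lemma}\label{lem:C}
Let $0<\theta<1/2$ and $f=f_\theta$. For $t\in\R^3$ put
\[
x_1=\tfrac{1+t_1}2+t_2,\quad x_2=\tfrac{1-t_1}2+t_3,\quad x_3=\tfrac{1-t_1}2-t_3,\quad x_4=\tfrac{1+t_1}2-t_2 .
\]
Then $f(u+w)$ is the minimum over $t$ of
\[
f(w)(\me^ux_1^2+\me^{-u}x_2^2)+f(u)(\me^wx_3^2+\me^{-w}x_4^2)+E_\theta(u,w)t_1^2+2f(u)f(w)(t_2^2+t_3^2).
\]
\end{lemma}

\begin{proposition}\label{prop:tensor}
If $T$ and $T'$ are admissible, then $T\otimes T'$ is admissible with respect to the operators $u_i\otimes1+1\otimes u_i'$.
\end{proposition}
\begin{proof}
Let $L=T\otimes T'$. Call a pair $(F_0,F_1)$ of positive functions of $(u,w)\in\R^2$ \emph{good} if
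\[
L^*F_0(u_0\otimes1,1\otimes u_0')L\le F_1(u_1\otimes1,1\otimes u_1').
\]
We name a pair by its $i$-th member. Tensoring the hypotheses shows that $\me^{\pm(u+w)}$ are good, and so are
\begin{equation}\label{eq:basic}
m_i=f_i(u)f_i(w),\qquad\me^{\pm u}f_i(w),\qquad f_i(u)\me^{\pm w}.
\end{equation}
We must prove that $f_i(u+w)$ is good.

\emph{Case $\theta_0\le1/2\le\theta_1$.} For $\theta\le1/2$ we have $f_\theta(w)\ge\me^{(1-2\theta)|w|}$. Also $|(\log f_\theta)'|\le1-2\theta$, because $x\coth x$ is $1$-Lipschitz. Hence $f_\theta(u+w)\le f_\theta(u)f_\theta(w)$. Applying this to $\theta_0$ and $\bt_1$ gives $f_0(u+w)\le m_0$ and $m_1\le f_1(u+w)$, which suffices.

\emph{Case $\theta_1<1/2$.} Positive combinations and pointwise limits of good pairs are good. There is one more rule, familiar from the theory of operator means \cite{KA}. If $F_i^1,\dots,F_i^n$ are good and $l_r(t)=c_r+\sum_kc_{rk}t_k$ are real affine functions, then
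\begin{equation}\label{eq:rule}
F_i=\min_t\sum_rF_i^r\,l_r(t)^2\quad\text{is good, provided it is positive.}
\end{equation}
Indeed, let $t(u,w)$ be a minimizer for $i=1$. Given a vector $x$, put $y_r=c_rx+\sum_kc_{rk}\,t_k(u_1\otimes1,1\otimes u_1')x$. Then
\[
\langle x,F_1x\rangle=\sum_r\langle y_r,F_1^ry_r\rangle\ge\sum_r\langle Ly_r,F_0^rLy_r\rangle\ge\langle Lx,F_0Lx\rangle,
\]
where the last step uses the definition of $F_0$ in each coordinate of a joint eigenbasis. In particular the parallel sum $(1/F_i^1+1/F_i^2)^{-1}$ is good. By approximation, so is the reciprocal of a convergent positive integral of reciprocals of good pairs.

The function $\phi$ of Lemma \ref{lem:B} is holomorphic and bounded on the strip $|\Im z|\le\pi/2$. Integrating $\phi(z)/\sinh(z-u)$ along the boundary gives
\[
\phi(u)=\frac{\sin\pi\theta_1}{\pi}\int_\R\frac{\cosh((1-2\theta_1)t)}{\cosh^2t}\,\frac{\md t}{\me^{u-t}+\me^{t-u}} .
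\]
Thus $\phi(u)f_i(w)$ is a positive integral of parallel sums of multiples of $\me^{\pm u}f_i(w)$, and is good. So is $f_i(u)\phi(w)$. Put $s_i=\phi/f_i$ and $\Psi_i=m_i/B_{\theta_1}[s_i(u),s_i(w)]$. By Lemma \ref{lem:A},
\[
\frac1{\Psi_i}=\frac c{m_i}+\int_0^1\!\!\int_{[0,\infty)}\frac{\md\nu(r)\,\md t}{t\,\phi(u)f_i(w)+(1-t)f_i(u)\phi(w)+r\,m_i},
\]
so $\Psi_i$ is good. Now $\Psi_1=E_{\theta_1}$ because $s_1=h_{\theta_1}^2$, and $\Psi_0\ge E_{\theta_0}$ by Lemma \ref{lem:B}. Therefore $E_{\theta_i}$ is good. Lemma \ref{lem:C}, \eqref{eq:basic} and \eqref{eq:rule} now show that $f_i(u+w)$ is good.

\emph{Case $\theta_0>1/2$.} For positive definite $P_0,P_1$, the inequality $T^*P_0T\le P_1$ is equivalent to $TP_1^{-1}T^*\le P_0^{-1}$. Hence $T$ is admissible for $(\theta_0,\theta_1)$ if and only if $T^*$ is admissible for $(\bt_1,\bt_0)$, and the previous case applies.
\end{proof}

\section{Hypercontractivity}\label{sec:hyper}

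Let $1<p\le q<\infty$, $\theta_0=1/q$ and $\theta_1=1/p$. We begin with the second variation of the norms.

Given a faithful state $\omega$ with eigenvalues $\ell_m$, we write operators as matrices in an eigenbasis. Put $u_{mn}=\frac12\log(\ell_m/\ell_n)$, $x^\circ=x-\tr(\omega x)1$ and, for a positive function $F$,
\[
Q_\omega(F,x)=\sum_{m,n}\sqrt{\ell_m\ell_n}\,F(u_{mn})\,|x_{mn}|^2 .
\]
Since $u_{mm}=0$, bounded operators satisfy
\begin{equation}\label{eq:split}
Q_\omega(F,x)=F(0)|\tr\omega x|^2+Q_\omega(F,x^\circ).
\end{equation}
A matrix is \emph{finite} if it has finitely many non-zero entries.

\begin{lemma}\label{lem:second}
Let $\omega_0,\omega_1$ be faithful states and $T$ a unital completely positive map such that $\tr\omega_0T(x)=\tr\omega_1x$ and $\|T(x)\|_{q,\omega_0}\le\|x\|_{p,\omega_1}$ for all $x$. Then, for every finite matrix $x$,
\[
Q_{\omega_0}(\me^{\pm u},Tx^\circ)\le Q_{\omega_1}(\me^{\pm u},x^\circ),\qquad Q_{\omega_0}(f_0,Tx^\circ)\le Q_{\omega_1}(f_1,x^\circ).
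\]
\end{lemma}
\begin{proof}
We have $Q_\omega(\me^{-u},x)=\tr\omega x^*x$ and $Q_\omega(\me^u,x)=\tr\omega xx^*$, so the first two inequalities follow from the Kadison--Schwarz inequality. For the third we may take $x$ self-adjoint, because $f_i$ is even and $T$ preserves adjoints.

For a positive definite matrix $A$ with eigenvalues $\alpha_m$ and a self-adjoint matrix $A'$, the coefficient of $t^2$ in $\tr(A+tA')^p$ is
\[
\frac p2\sum_{m,n}\frac{\alpha_m^{p-1}-\alpha_n^{p-1}}{\alpha_m-\alpha_n}|A'_{mn}|^2 .
\]
Apply this to a finite block of $A=\omega^{1/p}$ and $A'=\omega^{1/2p}x\omega^{1/2p}$. Using \eqref{eq:split} and $f_{1/p}(0)=p-1$ we get
\[
\|1+tx\|_{p,\omega}=1+t\tr\omega x+\tfrac12t^2Q_\omega(f_{1/p},x^\circ)+O(t^3).
\]
Let $y$ be a finite self-adjoint matrix for $\omega_0$. By H\"older's inequality,
\[
\tr\big(\omega_0^{1/2}(1+ty)\,\omega_0^{1/2}\,T(1+tx)\big)\le\|1+ty\|_{q',\omega_0}\|1+tx\|_{p,\omega_1}.
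\]
The terms of order $0$ and $1$ agree. Those of order $2$, together with \eqref{eq:split}, give
\[
2\tr\big(\omega_0^{1/2}y\,\omega_0^{1/2}\,Tx^\circ\big)\le Q_{\omega_1}(f_1,x^\circ)+Q_{\omega_0}(1/f_0,y).
\]
Choose $y_{mn}=f_0(u_{mn})(Tx^\circ)_{mn}$ for $m,n\le N$ and zero otherwise, and let $N\to\infty$.
\end{proof}

We first treat Gaussian maps that satisfy our criterion with a margin. Equip the two coordinate spaces of \eqref{eq:forms} with the operators $\diag(w_k)$. Up to the end of Proposition \ref{prop:strict} we assume that
\begin{equation}\label{eq:H}
X/\lambda\ \text{ is admissible for some }0<\lambda<1 .
\end{equation}
By \eqref{eq:forms} this implies $X^TS_0(\theta_0)X+Y<S_1(\theta_1)$. For small $\eps>0$ the same inequality holds with $\theta_0-2\eps$ and $\theta_1+2\eps$. Write $\Phi(x)=\sum_nL_n^*xL_n$. Lemma \ref{lem:trace}, applied to the normalizations of $\Phi_*(\rho_0^{\theta_0-2\eps})$ and $\rho_1^{\theta_1+2\eps}$, shows that
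\begin{equation}\label{eq:HS}
G_n=\rho_1^{-\theta_1/2-\eps}L_n\rho_0^{\theta_0/2-\eps}\quad\text{satisfy}\quad\sum_n\|G_n\|_2^2<\infty .
\end{equation}
Put $K_n=\rho_1^\eps G_n\rho_0^\eps$, $\N(A)=\sum_nK_n^*AK_n$ and $\N_*(A')=\sum_nK_nA'K_n^*$. Then
\begin{equation}\label{eq:N}
\N(\rho_1^{\theta_1/2}x\rho_1^{\theta_1/2})=\rho_0^{\theta_0/2}\Phi(x)\rho_0^{\theta_0/2}.
\end{equation}
Let $\Lambda$ be the norm of $\N:\I_p\to\I_q$. It is finite by \eqref{eq:HS}, and $x=1$ shows that $\Lambda\ge1$. We shall prove that $\Lambda=1$.

Let $\mathcal S_i$ be the space of operators $\rho_i^\delta x\rho_i^\delta$ with $\delta>0$ and $x$ bounded. Its elements are trace class, and it is stable under left and right multiplication by the $b_k$. The maps $\N$ and $\N_*$ send bounded operators into $\mathcal S_0$ and $\mathcal S_1$ respectively.

\begin{lemma}\label{lem:max}
There are faithful states $\omega_0,\omega_1$, with $\omega_i^t\in\mathcal S_i$ for all $t>0$, such that
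\begin{equation}\label{eq:EL}
\N(\omega_1^{\theta_1})=\Lambda\,\omega_0^{\theta_0},\qquad\N_*(\omega_0^{\bt_0})=\Lambda\,\omega_1^{\bt_1}.
\end{equation}
\end{lemma}
\begin{proof}
Polar decomposition and the Cauchy--Schwarz inequality give
\[
|\tr A'\N(A)|^2\le\tr\big(|A'|\,\N(|A^*|)\big)\,\tr\big(|A'^*|\,\N(|A|)\big),
\]
so $\Lambda$ can be computed on positive operators. By \eqref{eq:HS}, $\N$ maps weakly convergent sequences of $\I_p$ to trace norm convergent ones. Hence $\|\N(A)\|_q=\Lambda$ for some $A\ge0$ with $\|A\|_p=1$. Define $\omega_1=A^p$ and $\omega_0=(\N(A)/\Lambda)^q$. Then $\tr A\,\N_*(\omega_0^{\bt_0})=\Lambda$, while $\|\N_*(\omega_0^{\bt_0})\|_{p'}\le\Lambda$. Strict convexity of $\I_{p'}$ yields the second equation in \eqref{eq:EL}.

A positive operator lies in $\mathcal S_i$ if and only if it is dominated by a multiple of a positive power of $\rho_i$. By \eqref{eq:EL} this holds for one power of $\omega_i$. It then holds for larger powers trivially, and for smaller ones by the L\"owner--Heinz inequality.

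For faithfulness of both states it suffices, by \eqref{eq:EL}, to show that $\sum_n|\langle\varphi,K_n\psi\rangle|^2>0$ for all non-zero $\varphi,\psi$. By \eqref{eq:H}, $Y+\mi(J-X^TJX)>0$. So, for small $\delta>0$, the pair $(X,Y-\delta1)$ defines a Gaussian map $\Phi'$, and
\[
\Phi(x)=\int\Phi'(W(\zeta)^*xW(\zeta))\,\md\gamma(\zeta)
\]
for a non-degenerate Gaussian measure $\gamma$. Choose a Kraus operator $L'$ of $\Phi'$ with $L'\rho_0^{\theta_0/2}\psi\ne0$. The bound \eqref{eq:HS} also holds for $\Phi'$, so this vector is $\rho_1^{\theta_1/2}\chi$ with $0\neq\chi\in\operatorname{Ran}\rho_1^\eps$. In multi-index notation, $\|a^{\dagger m}a^n\chi\|\le C^{1+|m+n|}\sqrt{|m+n|!}$. Therefore $W(\zeta)\rho_1^{\theta_1/2}\chi=\rho_1^{\theta_1/2}\chi_\zeta$, where
\[
\chi_\zeta=\me^{-|\zeta|^2/2}\sum_{m,n}\frac{\zeta^m(-\bar\zeta)^n}{m!\,n!}\,\me^{\theta_1(m-n)\cdot v}\,a^{\dagger m}a^n\chi
\]
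converges for every $\zeta$. It follows that
\[
\sum_n|\langle\varphi,K_n\psi\rangle|^2\ge\int|\langle\varphi,\chi_\zeta\rangle|^2\,\md\gamma(\zeta),
\]
first for $\varphi\in\operatorname{Ran}\rho_1^{\theta_1/2}$ and then, by Fatou's lemma, for all $\varphi$. If the integral vanishes, then $\langle\varphi,a^{\dagger m}a^n\chi\rangle=0$ for all $m,n$. This gives $\langle\varphi,W(\zeta)\chi\rangle=0$ for all $\zeta$, and $\varphi=0$ by irreducibility of the Weyl operators.
\end{proof}

The Gaussian structure now enters through two commutation relations. On $\mathcal S_i$ define
\[
\nabla_k^\theta A=\frac{\me^{\theta w_k}Ab_k^*-\me^{-\theta w_k}b_k^*A}{2\sinh w_k},\qquad
\delta_k^\theta A=\frac{\me^{\bt w_k}Ab_k-\me^{-\bt w_k}b_kA}{2\sinh w_k}.
\]

\begin{lemma}\label{lem:inter}
On $\mathcal S_1$ we have
\[
\nabla_j^{\theta_0}\N=\sum_kX_{jk}\,\N\nabla_k^{\theta_1},\qquad\N\delta_k^{\theta_1}=\sum_jX_{jk}\,\delta_j^{\theta_0}\N .
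\]
\end{lemma}
\begin{proof}
Let $U_i(z)=\rho_i^{\theta_i/2}\widetilde W_i(z)\rho_i^{\theta_i/2}$. We claim that
\[
\nabla_k^{\theta_i}U_i(z)=\mi z^kU_i(z),\qquad\delta_k^{\theta_i}U_i(z)=-\mi\,\frac{\partial U_i(z)}{\partial z^k},
\]
with Wirtinger derivatives. By \eqref{eq:comm}, these are the identities
\[
\frac{[\widetilde W,b_k^*]}{2\sinh w_k}=\mi z^k\widetilde W,\qquad
\frac{\me^{w_k}\widetilde Wb_k-\me^{-w_k}b_k\widetilde W}{2\sinh w_k}=-\mi\,\frac{\partial\widetilde W}{\partial z^k},
\]
multiplied on both sides by $\rho_i^{\theta_i/2}$. They are checked mode by mode from $\widetilde W=\me^{\alpha a^\dagger}\me^{\beta a}\me^{-n\alpha\beta}$, where $n=1/(\me^{2v}-1)$ and $\alpha=-\bar\beta$. For instance, $\partial_\beta\widetilde W=\widetilde Wa-n\alpha\widetilde W=(n+1)\widetilde Wa-na\widetilde W$.

By \eqref{eq:cp} and \eqref{eq:N}, $\N(U_1(z))=U_0(Xz)$. Hence both relations hold on every $U_1(z)$. Each side of each relation is a linear combination of maps $A\mapsto\sum_nP_n^*AP_n'$, where $P_n,P_n'$ have the form $K_n$, $b_kK_n$ or $K_nb_j$. By \eqref{eq:HS} these maps are weak$^*$ continuous on $\B(\h_1)$. Since the span of the $U_1(z)$ is weak$^*$ dense, the lemma follows.
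\end{proof}

\begin{proposition}\label{prop:strict}
Under \eqref{eq:H} we have $\Lambda=1$.
\end{proposition}
\begin{proof}
Take $\omega_0,\omega_1$ from Lemma \ref{lem:max} and consider the finite numbers
\[
\mathcal E_i=\sum_k\tr\big(\omega_i^{\bt_i}\,\delta_k^{\theta_i}\nabla_k^{\theta_i}\omega_i^{\theta_i}\big)
=\sum_k\tr\Big(\big(\nabla_k^{\bt_i}\omega_i^{\bt_i}\big)^*\,\nabla_k^{\theta_i}\omega_i^{\theta_i}\Big).
\]
Lemma \ref{lem:inter} gives $\sum_j\delta_j^{\theta_0}\nabla_j^{\theta_0}\N=\N\sum_k\delta_k^{\theta_1}\nabla_k^{\theta_1}$. Together with \eqref{eq:EL}, this implies
\begin{equation}\label{eq:equal}
\mathcal E_0=\mathcal E_1 .
\end{equation}
We now show that $\mathcal E_0\le\lambda^2\mathcal E_1$. In an eigenbasis of $\omega=\omega_i$,
\[
(\nabla_k^\theta\omega^\theta)_{mn}=(\ell_m\ell_n)^{\theta/2}\,\frac{(b_k^*)_{mn}}{\sinh w_k}\,\sinh\big(\theta(w_k+u_{mn})\big).
\]
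Let $x^i_k$ be the matrix with entries $(\ell_m\ell_n)^{-\theta_i/2}(\nabla_k^{\theta_i}\omega_i^{\theta_i})_{mn}$. Then
\[
\mathcal E_i=\mathcal Q_i(x^i),\qquad\text{where}\quad\mathcal Q_i(x)=\sum_kQ_{\omega_i}\big(f_i(w_k+\cdot\,),x_k\big).
\]

By \eqref{eq:EL}, the operators $\Lambda^{-1/2}\omega_1^{\theta_1/2}K_n\omega_0^{-\theta_0/2}$ extend to Kraus operators of a unital completely positive map $T$, which satisfies
\[
\N(\omega_1^{\theta_1/2}x\,\omega_1^{\theta_1/2})=\Lambda\,\omega_0^{\theta_0/2}T(x)\,\omega_0^{\theta_0/2}.
\]
The second equation in \eqref{eq:EL} gives $\tr\omega_0T(x)=\tr\omega_1x$. The definition of $\Lambda$ gives $\|T(x)\|_{q,\omega_0}\le\|x\|_{p,\omega_1}$. Thus Lemma \ref{lem:second} applies.

Let $H_1$ be the space of all $x^\circ$ with $x$ an $N\times N$ matrix, and $H_0$ the space of $N'\times N'$ matrices. Give $H_i$ the squared norm $Q_{\omega_i}(1,\cdot)$, and let $u_i$ multiply the entry $(m,n)$ by $u_{mn}$. This operator preserves $H_1$ because it annihilates the diagonal. Lemma \ref{lem:second} says that $T$, followed by truncation, is an admissible map from $H_1$ to $H_0$.

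Let $x=(x_k)$ be a family of $N\times N$ matrices and put $y_j=\sum_kX_{jk}T(x_k)$. Apply Proposition \ref{prop:tensor} to $X/\lambda$ and this map, and let $N'\to\infty$. We obtain $\mathcal Q_0(y^\circ)\le\lambda^2\mathcal Q_1(x^\circ)$. The means satisfy $\tr\omega_0y_j=\sum_kX_{jk}\tr\omega_1x_k$, so \eqref{eq:H} gives
\[
\sum_jf_0(w_j)|\tr\omega_0y_j|^2\le\lambda^2\sum_kf_1(w_k)|\tr\omega_1x_k|^2 .
\]
Adding the two inequalities and using \eqref{eq:split}, we get $\mathcal Q_0(y)\le\lambda^2\mathcal Q_1(x)$.

Take for $x_k$ the $N\times N$ corner of $x^1_k$, so that $\mathcal Q_1(x)\le\mathcal E_1$. As $N\to\infty$, Lemma \ref{lem:inter} and \eqref{eq:EL} give
\[
\omega_0^{\theta_0/2}y_j\,\omega_0^{\theta_0/2}\longrightarrow\Lambda^{-1}\sum_kX_{jk}\,\N(\nabla_k^{\theta_1}\omega_1^{\theta_1})=\nabla_j^{\theta_0}\omega_0^{\theta_0}.
\]
So $y_j\to x_j^0$ entrywise, and Fatou's lemma yields $\mathcal E_0\le\lambda^2\mathcal E_1$.

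By \eqref{eq:equal}, $\mathcal E_1=0$. Hence $A=\omega_1^{\theta_1}$ satisfies $\nabla_k^{\theta_1}A=0$ for all $k$, that is,
\[
a_jA=\me^{-2\theta_1v_j}Aa_j,\qquad Aa_j^\dagger=\me^{-2\theta_1v_j}a_j^\dagger A .
\]
By the first relation the vacuum is an eigenvector of $A$. By the second, $A$ is a multiple of $\rho_1^{\theta_1}$. Thus $\omega_1=\rho_1$, and $\Lambda=\|\N(\rho_1^{\theta_1})\|_q=\|\rho_0^{\theta_0}\|_q=1$.
\end{proof}

We can now remove \eqref{eq:H} and prove the converse.

\begin{theorem}\label{thm:main}
Let $\Phi$ be a Gaussian map, let $\rho_0$ and $\rho_1=\Phi_*\rho_0$ be faithful Gaussian states, and let $1<p\le q<\infty$. The following are equivalent:
\begin{enumerate}
\item $\|\Phi(x)\|_{q,\rho_0}\le\|x\|_{p,\rho_1}$ for all $x\in\B(\h_1)$;
\item there is $C<\infty$ such that $\|\Phi(x)\|_{q,\rho_0}\le C\|x\|_{p,\rho_1}$ for all $x\in\B(\h_1)$;
\item $X^T\big(S_0(1/q)-S_0\big)X\le S_1(1/p)-S_1$.
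\end{enumerate}
In particular, for a Gaussian QMS with a faithful invariant Gaussian state, $\T_t$ is a contraction from $L^p$ to $L^q$ when \eqref{eq:introcrit} holds and is unbounded otherwise.
\end{theorem}
\begin{proof}
Clearly 1 implies 2. Assume 2, take $0<t_1<1/p$ and $t_0>1/q$, and put $x_n=\min(\rho_1^{-t_1},n)$. By H\"older's inequality,
\[
\tr\rho_0^{t_0}\Phi(x_n)\le C\,\|\rho_0^{t_0-1/q}\|_{q'}\,\|\rho_1^{1/p-t_1}\|_p<\infty .
\]
Letting $n\to\infty$ and using Lemma \ref{lem:trace}, we find $X^TS_0(t_0)X+Y<S_1(t_1)$. Now let $t_0\to1/q$ and $t_1\to1/p$. Since $Y=S_1-X^TS_0X$, this gives 3.

Assume 3. By \eqref{eq:cp} and \eqref{eq:forms}, $X$ is admissible. Let $\mathcal P$ be the Gaussian QMS with drift $-1$ and invariant state $\rho_1$, so that $\mathcal P_t(\widetilde W_1(z))=\widetilde W_1(\me^{-t}z)$. For $t>0$ the map $\Phi\circ\mathcal P_t$ satisfies \eqref{eq:H} with $\lambda=\me^{-t}$. Proposition \ref{prop:strict} and \eqref{eq:N} give
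\[
\|\Phi(\mathcal P_t(x))\|_{q,\rho_0}\le\|x\|_{p,\rho_1}.
\]
As $t\to0$, $\Phi(\mathcal P_t(x))\to\Phi(x)$ in the weak$^*$ topology, for which $\|\cdot\|_{q,\rho_0}$ is lower semicontinuous. This proves 1.
\end{proof}

\section{The decay of relative entropy}\label{sec:entropy}

We use that $D$ is lower semicontinuous and does not increase under channels \cite{OP}. We also use the following fact from \cite{MDSFT}. If the state $\omega$ is supported in a finite rank spectral projection of $\rho$, then the sandwiched R\'enyi divergence
\[
D_{p'}(\omega\|\rho)=p\log\|\rho^{-1/2p}\omega\rho^{-1/2p}\|_{p'}
\]
decreases to $D(\omega\|\rho)$ as $p\to\infty$.

\begin{theorem}\label{thm:entropy}
Let $\Phi,\rho_0,\rho_1$ be as in Theorem \ref{thm:main} and put $\eta=\|\hat S_0^{1/2}X\hat S_1^{-1/2}\|^2$. Then, for every state $\omega$ with $D(\omega\|\rho_0)<\infty$,
\[
D(\Phi_*\omega\|\rho_1)\le\eta\,D(\omega\|\rho_0).
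\]
Equality holds for some $\omega=W(\zeta)\rho_0W(\zeta)^*$ with $\zeta\ne0$.
\end{theorem}
\begin{proof}
The state $\omega=W(\zeta)\rho_0W(\zeta)^*$ has characteristic function $\me^{2\mi m^Tz}\tr\rho_0W(z)$, with $m=J^T\zeta$, and
\[
D(\omega\|\rho_0)=2\sum_jv_j|\zeta_j|^2=2m^T\hat S_0^{-1}m .
\]
Its image is the displacement of $\rho_1$ with parameter $X^Tm$. The largest ratio of the two relative entropies over $m\neq0$ is therefore $\eta$. In particular $\eta\le1$, and it remains to prove the inequality when $\eta<1$.

Fix $\eta<\kappa<1$ and let $q=p/\kappa$. Divide condition 3 of Theorem \ref{thm:main} by $p$. As $p\to\infty$, its two sides tend to $\kappa^{-1}X^T\hat S_0X$ and $\hat S_1$. Hence the condition holds for all large $p$.

Suppose first that $\omega$ is supported in a finite rank spectral projection of $\rho_0$. By Theorem \ref{thm:main} and H\"older's inequality,
\[
|\tr(\Phi_*\omega)x|\le\exp\big(D_{q'}(\omega\|\rho_0)/q\big)\,\|x\|_{p,\rho_1}.
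\]
Let $\Pi$ be a finite rank spectral projection of $\rho_1$ and write $\Pi(\Phi_*\omega)\Pi=t\tau$, with $\tau$ a state. Optimizing over $x=\Pi x\Pi$ gives
\[
D(\tau\|\rho_1)\le D_{p'}(\tau\|\rho_1)\le\kappa D_{q'}(\omega\|\rho_0)-p\log t .
\]
Let $\Pi\uparrow1$, then $p\to\infty$, then $\kappa\downarrow\eta$. This proves the inequality for such $\omega$.

For a general $\omega$, write $\Pi_n\omega\Pi_n=t_n\omega_n$, where $\Pi_n\uparrow1$ are finite rank spectral projections of $\rho_0$. Monotonicity under the pinching by $\Pi_n$ gives
\[
D(\omega\|\rho_0)\ge t_nD(\omega_n\|\rho_0)+t_n\log t_n+(1-t_n)\log(1-t_n).
\]
Thus $\limsup_nD(\omega_n\|\rho_0)\le D(\omega\|\rho_0)$, and lower semicontinuity completes the proof.
\end{proof}

\begin{corollary}\label{cor:rate}
Let $\T$ be a Gaussian QMS with a faithful invariant Gaussian state. Then $2\hat g$ is the lowest eigenvalue of $-\hat S^{-1}(Z^T\hat S+\hat SZ)$. Moreover $\hat g\ge g$, and $\hat g>0$ if and only if $\breve g>0$.
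\end{corollary}
\begin{proof}
By Theorem \ref{thm:entropy}, $\hat g$ is the largest constant such that $\me^{tZ^T}\hat S\me^{tZ}\le\me^{-2\hat gt}\hat S$ for all $t\ge0$. Differentiation at $t=0$ and Gronwall's lemma show that this is equivalent to $-(Z^T\hat S+\hat SZ)\ge2\hat g\hat S$, which proves the first claim.

Write $Z$ in the coordinates $z^k$, let $w=\diag(w_k)$, and put $C_s=-(\me^{sw}Z+Z^*\me^{sw})$. By \eqref{eq:cp} and \eqref{eq:forms}, $C_{\pm1}\ge0$. The form $-(Z^T\Sigma+\Sigma Z)$ is $C_0$ for $\Sigma=\breve S$, and $\frac12\int_{-1}^1C_s\,\md s$ for $\Sigma=\hat S$. For $|s|<1$ a direct computation gives
\[
(C_s)_{jk}=\sum_\pm\me^{(s\mp1)(w_j+w_k)/2}\,h_{(1\pm s)/2}(w_j-w_k)\,(C_{\pm1})_{jk}.
\]
The function $h_\theta$ is the Fourier transform of $\frac12\sin\pi\theta/(\cosh\pi t+\cos\pi\theta)$, which is strictly positive. Hence $z^*C_sz$ is an integral over $t$, with strictly positive densities, of the forms $C_{\pm1}$ evaluated at $\me^{(\mi t+(s\mp1)/2)w}z$. So $C_s\ge0$, and $C_sz=0$ exactly when $C_{\pm1}Pz=0$ for both signs and all spectral projections $P$ of $w$. This condition does not depend on $s$, so $\hat g>0$ if and only if $\breve g>0$.

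Finally, since $Z$ is real, the definition of $g$ gives $C_{\pm1}\ge2g\,\me^{\pm w}$. The formula above, applied to $Z+g$, yields $C_s\ge2g\,\me^{sw}$. Integrating over $s$ gives $\hat g\ge g$.
\end{proof}

\begin{remark}
The rate $\hat g$ is also a spectral gap in the sense of \cite{FPSU}, for the Bogoliubov--Kubo--Mori norm
\[
\|x\|_{\mathrm B}^2=\int_0^1\tr(\rho^sx^*\rho^{1-s}x)\,\md s=Q_\rho(\sinh u/u,\,x).
\]
For $\eta<1$, apply Lemma \ref{lem:second} to $\Phi$ with the exponents used in the proof of Theorem \ref{thm:entropy}. Divide by $p$ and let $p\to\infty$ and $\kappa\downarrow\eta$. This gives $\|\Phi(x^\circ)\|_{\mathrm B}^2\le\eta\|x^\circ\|_{\mathrm B}^2$ for finite matrices. The bound extends to all bounded $x$ by truncation, because $\|\cdot\|_{\mathrm B}^2\le Q(\cosh,\cdot)$ and $\Phi$ contracts the latter form. For $\eta=1$ it is the usual monotonicity of this norm. The operators $(\widetilde W_1(rz)-1)/r$, with $r\to0$, show that $\eta$ is optimal.
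\end{remark}

\begin{remark}
Theorem \ref{thm:entropy} contains the multimode constrained minimum output entropy inequality for all phase-covariant channels. This includes the amplifiers, which are not covered in \cite{OAI,BM}. Let $X=\sqrt k\,1$ with $k>0$, and let $Y$ be a multiple of the identity. Let $\omega$ have finite mean photon number and positive entropy $H(\omega)$. Choose for $\rho_0$ the product of identical thermal states with the same entropy, and let $\Delta$ be the mean photon number of $\omega$ minus that of $\rho_0$. If $v,v'$ are the parameters of $\rho_0,\rho_1$, then $\eta=kv'/v$ and
\[
D(\omega\|\rho_0)=2v\Delta,\qquad D(\Phi_*\omega\|\rho_1)=H(\rho_1)-H(\Phi_*\omega)+2kv'\Delta .
\]
The theorem therefore gives $H(\Phi_*\omega)\ge H(\Phi_*\rho_0)$.
\end{remark}

\section{The case of one mode}\label{sec:one}

For $d=1$ all the matrices in \eqref{eq:matrices} are multiples of $S$, and $\coth v=\sqrt{\det S}$. Let $\eta_t=\|S^{1/2}\me^{tZ}S^{-1/2}\|^2$. Then $\eta_t$ is the entropy contraction coefficient, $\hat g=\breve g$, and $\T_t$ is bounded from $L^p$ to $L^q$ if and only if
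\[
\eta_t\le\frac{\coth(v/p)-\coth v}{\coth(v/q)-\coth v}.
\]
In the high temperature limit $v\to0$ the right-hand side tends to Nelson's bound $(p-1)/(q-1)$.

Consider the model of \cite[Sections 6 and 7.1]{FPSU} with the single noise operator $\mu a$ and Hamiltonian $\Omega a^\dagger a+\kappa(a^{\dagger2}+a^2)/2$. Put $\gamma=\mu^2/2>0$ and assume $0<\kappa^2<\gamma^2+\Omega^2$. The invariant state is faithful, since $\det S=(\gamma^2+\Omega^2)/(\gamma^2+\Omega^2-\kappa^2)>1$. There $g=0$, so by \cite{LWW} no complete modified logarithmic Sobolev inequality holds. Nevertheless, Corollary \ref{cor:rate} and the value of $\breve g$ found in \cite{FPSU} give
\[
\hat g=\gamma\left(1-\frac{|\kappa|}{\sqrt{\gamma^2+\Omega^2}}\right)>0 .
\]

\appendix

\section{Proof of Lemma \ref{lem:A}}\label{app:A}

We use the following facts from \cite[Chapters 6 and 7]{SSV}. A positive function $F$ on $(0,\infty)$ is a \emph{complete Bernstein function} if it continues holomorphically to the upper half-plane with non-negative imaginary part. This holds if and only if $1/F$ is a Stieltjes function, and if and only if $F(s)/s$ is one.

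\emph{Step 1: construction of $B=B_\theta$.} For $0<t<1$ let $\chi_t(z)=\log(\sin tz/\sin z)$ on $|\Re z|<\pi$, with the branch that is real on both axes. On the half-strip $\Pi=\{z=x+\mi y:0<x<\pi,\ y>0\}$, the partial fraction expansion of the cotangent gives
\[
\partial_x\Im\chi_t=\Im\chi_t'=\sum_{k\ne0}\left(\frac y{|z-k\pi|^2}-\frac y{|z-k\pi/t|^2}\right).
\]
This is positive and strictly decreasing in $t$. Since $\theta<\bt$, we get $0<\Im\chi_{\bt}<\Im\chi_\theta$ on $\Pi$. At $x=\pi$ we have $\Im\chi_\theta=\pi/2+\arg\sin(\theta\pi+\mi\theta y)>\pi/2$.

Hence, for each $\varphi\in(0,\pi/2)$, the level set $\Im\chi_\theta=\varphi$ in $\Pi$ is a smooth graph $x=x(y)$, $y>0$. Along it $\Re\chi_\theta$ is strictly monotone, because $\chi_\theta'\ne0$. It tends to $-\infty$ as $y\to\infty$. It tends to $+\infty$ as $y\to0$, because then $x(y)\to\pi$. So $\me^{2\chi_\theta}$ maps $\Pi'=\{z\in\Pi:\Im\chi_\theta<\pi/2\}$ biholomorphically onto the upper half-plane. The formula $B(\me^{2\chi_\theta})=\me^{2\chi_{\bt}}$ then defines a holomorphic self-map of that half-plane.

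The product formula for the sine shows that $\me^{2\chi_\theta}$, as a function of $z^2$, maps $(-\infty,\pi^2)$ onto $(0,\infty)$ with positive derivative. Its local inverses send nearby points of the upper half-plane to squares of points of $\Pi'$. Thus $B$ continues across $(0,\infty)$ with positive values, and is a complete Bernstein function. Taking $z=\mi u$ gives $B(h_\theta(u)^2)=h_{\bt}(u)^2$. In particular $B(\theta^2)=\bt^2$.

\emph{Step 2: the derivative.} Let $s=h_\theta(u)^2$ and $B=h_{\bt}(u)^2$. By the addition formulas, multiplication by $2h_\theta h_{\bt}\sinh u$ turns $\coth u$, $\coth\theta u$ and $\coth\bt u$ into $1-s-B$, $1-s+B$ and $1+s-B$ respectively. Hence, with $R=(B-\bt^2)/(s-\theta^2)$,
\[
\frac{sB'}B=\frac{\coth u-\bt\coth\bt u}{\coth u-\theta\coth\theta u}
=\frac{\theta-(1+\bt)s-\theta B}{\bt-\bt s-(1+\theta)B}=\frac{1+\bt+\theta R}{\bt+(1+\theta)R}.
\]
Equivalently,
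\begin{equation}\label{eq:ode}
sB'(s)=\frac\theta{1+\theta}\,B+\frac2{1+\theta}\left(\frac{\bt}B+(1+\theta)\frac RB\right)^{-1},
\end{equation}
and this holds for all $s>0$ by analyticity. Write $1/B(s)=c+\int(s+r)^{-1}\md\nu(r)$. Then
\[
\frac RB=\bt^2\,\frac{1/B(\theta^2)-1/B(s)}{s-\theta^2}=\bt^2\int\frac{\md\nu(r)}{(\theta^2+r)(s+r)}
\]
is a Stieltjes function as well. By \eqref{eq:ode}, $sB'(s)$ is a complete Bernstein function. Hence $B'$ is a non-zero Stieltjes function.\qed

\section{Proof of Lemma \ref{lem:B}}\label{app:B}

Let $c(x)=x\coth x\ge1$. On $(0,\infty)$ the function $c''(x)=2(x\cosh x-\sinh x)/\sinh^3x$ is positive. It is also decreasing, by the monotone form of l'H\^opital's rule, since the quotient of the derivatives of its numerator and denominator is $4x/(3\sinh2x)$. So $c'$ is increasing and concave. For $v>0$ put
\[
\alpha_\theta=-(\log h_\theta)'(v)=\frac{c(v)-c(\theta v)}v>0,\qquad
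\varphi_\theta=\alpha_{\theta_1}+\alpha_{\bt_1}+\alpha_\theta-\alpha_{\bt}.
\]
The sum $\alpha_\theta+\alpha_{\bt}$ increases with $\theta\in(0,1/2]$, because $c$ is convex. This has two consequences. First, $r=\phi/(h_{\theta_0}h_{\bt_0})$ is a non-increasing function of $v$. Second, for $\theta\le\theta_1$,
\[
\varphi_\theta\ge2\alpha_\theta=\frac2v\int_{\theta v}^vc'(x)\,\md x\ge\bt\big(c'(\theta v)+c'(v)\big)\ge\bt\big(c'(\theta v)+c'(\bt v)\big)=-\bt\,\partial_\theta\varphi_\theta ,
\]
where we used the concavity of $c'$. We also have
\[
\partial_\theta\log f_\theta=-\frac{c(\theta v)}\theta-\frac{c(\bt v)}{\bt}\le-\frac1\theta-\frac1{\bt},\qquad
\partial_\theta\log\alpha_{\bt}=\frac{v\,c'(\bt v)}{c(v)-c(\bt v)}\le\frac1\theta .
\]
These three estimates show that $f_\theta\alpha_{\bt}/\varphi_\theta$ is non-increasing in $\theta\in(0,\theta_1]$.

Now $-(\log s)'=\varphi_{\theta_0}$, and $s\le\phi/f_1=h_{\theta_1}^2$. By Lemma \ref{lem:A} the function $t\mapsto tB_{\theta_1}'(t)$ is non-decreasing. Its value at $h_{\theta_1}^2$ is $h_{\bt_1}^2\alpha_{\bt_1}/\alpha_{\theta_1}=2\phi f_1\alpha_{\bt_1}/\varphi_{\theta_1}$. Therefore
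\[
-\frac{\md}{\md v}B_{\theta_1}(s(v))\le2\phi\,\frac{f_1\alpha_{\bt_1}}{\varphi_{\theta_1}}\,\varphi_{\theta_0}\le2\phi f_0\alpha_{\bt_0}=-r\,\frac{\md}{\md v}h_{\bt_0}^2 .
\]
By evenness and continuity it is enough to consider $0<u<w$. Since $r$ is non-increasing and $s=r\,h_{\theta_0}^2$,
\begin{align*}
B_{\theta_1}(s(u))-B_{\theta_1}(s(w))&\le r(u)\big(h_{\bt_0}(u)^2-h_{\bt_0}(w)^2\big),\\
s(u)-s(w)&\ge r(u)\big(h_{\theta_0}(u)^2-h_{\theta_0}(w)^2\big)>0 .
\end{align*}
Dividing the first inequality by the second proves the lemma.\qed

\section{Proof of Lemma \ref{lem:C}}\label{app:C}

Put $m=f(u)f(w)$ and $y=E_\theta(u,w)/m>0$, and define
\[
\beta_1=h_{\bt}(u)\me^{-\theta u},\quad\beta_2=h_{\bt}(u)\me^{\theta u},\quad\beta_3=h_{\bt}(w)\me^{-\theta w},\quad\beta_4=h_{\bt}(w)\me^{\theta w}.
\]
The identity $h_{\bt}(u)\me^{\mp\theta u}+h_\theta(u)\me^{\pm\bt u}=1$ shows that $1/\beta_1,\dots,1/\beta_4$ equal $1+\me^u/f(u)$, $1+\me^{-u}/f(u)$, $1+\me^w/f(w)$ and $1+\me^{-w}/f(w)$. For $|u|\ne|w|$ it also gives
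\begin{gather*}
\frac{f(u+w)}m=\frac{(1-\beta_1)(1-\beta_3)-(1-\beta_2)(1-\beta_4)}{\beta_2\beta_4-\beta_1\beta_3}=\frac{\beta_1+\beta_3-\beta_2-\beta_4}{\beta_1\beta_3-\beta_2\beta_4}-1,\\
y=\frac{(1-\beta_1)(1-\beta_2)-(1-\beta_3)(1-\beta_4)}{\beta_1\beta_2-\beta_3\beta_4}=1-\frac ab,
\end{gather*}
where $a=\beta_1+\beta_2-\beta_3-\beta_4$ and $b=\beta_1\beta_2-\beta_3\beta_4$.

Since $\sum_kx_k^2=1+t_1^2+2t_2^2+2t_3^2$, the expression in the lemma, divided by $m$, is
\[
\sum_k\frac{x_k^2}{\beta_k}+(y-1)t_1^2-1 .
\]
It is strictly convex in $t$, as its original form shows. Let $P=\beta_1+\beta_4$ and $Q=\beta_2+\beta_3$. Minimizing over $t_2,t_3$ leaves
\[
\frac{(1+t_1)^2}P+\frac{(1-t_1)^2}Q+(y-1)t_1^2-1,
\]
whose minimum over $t_1$ is
\[
\frac{4+(y-1)(P+Q)}{P+Q+(y-1)PQ}-1=\frac{4b-a(P+Q)}{b(P+Q)-aPQ}-1 .
\]
Expanding, one finds
\begin{align*}
4b-a(P+Q)&=(Q-P)(\beta_1+\beta_3-\beta_2-\beta_4),\\
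b(P+Q)-aPQ&=(Q-P)(\beta_1\beta_3-\beta_2\beta_4).
\end{align*}
The minimum therefore equals $f(u+w)/m$ on the dense set where $|u|\ne|w|$ and $P\ne Q$. By continuity it does so everywhere.\qed

{\footnotesize
\begin{thebibliography}{99}
\bibitem{AE} A. Arnold, J. Erb, Sharp entropy decay for hypocoercive and non-symmetric Fokker--Planck equations with linear drift, arXiv:1409.5425.
\bibitem{BM} S. Beigi, H. Mehrabi, From qubit tensorization to Gaussian optimizers in bosonic systems, arXiv:2610.28902.
\bibitem{BR} S. Beigi, S. Rahimi-Keshari, A meta logarithmic-Sobolev inequality for phase-covariant Gaussian channels, \emph{Ann. Henri Poincar\'e} 26 (2025).
\bibitem{CS} R. Carbone, E. Sasso, Hypercontractivity for a quantum Ornstein--Uhlenbeck semigroup, \emph{Probab. Theory Related Fields} 140 (2008), 505--522.
\bibitem{CM} E. Carlen, J. Maas, Gradient flow and entropy inequalities for quantum Markov semigroups with detailed balance, \emph{J. Funct. Anal.} 273 (2017), 1810--1869.
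\bibitem{CMG} A. Chojnowska-Michalik, B. Goldys, Nonsymmetric Ornstein--Uhlenbeck semigroup as second quantized operator, \emph{J. Math. Kyoto Univ.} 36 (1996), 481--498.
\bibitem{DVV} B. Demoen, P. Vanheuverzwijn, A. Verbeure, Completely positive maps on the CCR-algebra, \emph{Lett. Math. Phys.} 2 (1977), 161--166.
\bibitem{DH} G. De Palma, S. Huber, The conditional entropy power inequality for quantum additive noise channels, \emph{J. Math. Phys.} 59 (2018), 122201.
\bibitem{DTG} G. De Palma, D. Trevisan, V. Giovannetti, The one-mode quantum-limited Gaussian attenuator and amplifier have Gaussian maximizers, \emph{Ann. Henri Poincar\'e} 19 (2018).
\bibitem{FPSU} F. Fagnola, D. Poletti, E. Sasso, V. Umanit\`a, The spectral gap of a Gaussian quantum Markovian generator, arXiv:2405.04947.
\bibitem{GA} Y. Gao, G. Adesso, Gaussian is all you need: R\'enyi optimizers and optical channel simulation, arXiv:2611.33955.
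\bibitem{KA} F. Kubo, T. Ando, Means of positive linear operators, \emph{Math. Ann.} 246 (1980), 205--224.
\bibitem{Li1} Z. Li, On the existence of the KMS spectral gap in Gaussian quantum Markov semigroups, arXiv:2512.23414.
\bibitem{Li2} Z. Li, Second quantization and compactness of induced Gaussian quantum Markov semigroups, arXiv:2610.13358.
\bibitem{Lieb} E. H. Lieb, Gaussian kernels have only Gaussian maximizers, \emph{Invent. Math.} 102 (1990), 179--208.
\bibitem{LWW} Z. Liu, J. Wan, J. Wu, Entropy contraction and hypercontractivity for Gaussian quantum Markov semigroups, arXiv:2610.06201.
\bibitem{MDSFT} M. M\"uller-Lennert, F. Dupuis, O. Szehr, S. Fehr, M. Tomamichel, On quantum R\'enyi entropies: a new generalization and some properties, \emph{J. Math. Phys.} 54 (2013), 122203.
\bibitem{Nelson} E. Nelson, The free Markoff field, \emph{J. Funct. Anal.} 12 (1973), 211--227.
\bibitem{OP} M. Ohya, D. Petz, \emph{Quantum Entropy and Its Use}, Springer, 1993.
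\bibitem{OAI} OpenAI, The entropy photon-number inequality, preprint dated 24 September 2026, \texttt{github.com/openai/math}.
\bibitem{Young} Quantum sharp Young inequality, preprint, arXiv:2612.16469.
\bibitem{SSV} R. Schilling, R. Song, Z. Vondra\v cek, \emph{Bernstein Functions}, 2nd ed., De Gruyter, 2012.
\bibitem{SLW} K. Seshadreesan, L. Lami, M. M. Wilde, R\'enyi relative entropies of quantum Gaussian states, \emph{J. Math. Phys.} 59 (2018), 072204.
\bibitem{Wirth} M. Wirth, The KMS and GNS spectral gap of quantum Markov semigroups, arXiv:2604.21630.
\end{thebibliography}}

\end{document}
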